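\documentclass[11pt]{article}

\usepackage{amsthm,amsmath,amsfonts,amssymb,a4wide}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\bn}{{\mathbf n}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Var}{\operatorname{Var}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{defin}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\begin{document}
\title{A phantom distribution function and the critical window\\ for two-neighbour bootstrap percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

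\begin{abstract}
We find the limit law of the percolation threshold in two-neighbour bootstrap percolation on $\{1,\ldots,n\}^d$, for every $d\geq 2$. Centred at its median and multiplied by an explicit constant times $(\ln n)^d$, the threshold converges, with all moments, to a Gumbel law for minima. In the plane the critical window therefore has width of exact order $(\ln n)^{-2}$, which answers a question of Gravner and Holroyd. The proof replaces the threshold by a minimum of independent variables. Their common law, a phantom distribution function, is known only implicitly, but we show that it is regular on the scale of the window. For planar rectangles of arbitrary shape we obtain a uniform approximation and locate the shape at which this phantom distribution function ceases to apply.
\end{abstract}

\noindent {\em Keywords:}
bootstrap percolation; critical window; phantom distribution function; Gumbel law; metastability

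\noindent{\em MSClassification 2020:} 60K35, 60G70, 82B43.

\section{Introduction and statement of results}
\subsection{The critical window in bootstrap percolation}

Bootstrap percolation goes back to Chalupa, Leath and Reich \cite{CLR79}. Fix $d\geq2$ and let $\{U_x: x\in\Z^d\}$ be independent and uniform on $[0,1]$. At level $p$ a site $x$ is {\em occupied} if $U_x\leq p$. A {\em box} is a product of $d$ finite intervals of $\Z$. In the two-neighbour model on a box $R$, the occupied sites of $R$ are infected at the start. Any other site of $R$ becomes infected as soon as at least two of its nearest neighbours in $R$ are infected, and no site recovers. We say that $R$ is {\em spanned} if all its sites are eventually infected.

For $\bn=(n_1,\ldots,n_d)\in\N^d$ put $\bn^*=n_1\cdots n_d$ and define the {\em threshold}
\[
T_\bn:=\min\Big\{p:\ \prod_{i=1}^d\{1,\ldots,n_i\}\text{ is spanned at level }p\Big\}.
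\]
We write $T_n$ if $\bn=(n,\ldots,n)$. Let $p_\alpha(n)$ be the $\alpha$-quantile of $T_n$. The median $p_c(n):=p_{1/2}(n)$ is known as the critical probability.

The {\em location} of $T_n$ has been studied in depth. Aizenman and Lebowitz \cite{AL88} found its order. Holroyd \cite{Hol03} for $d=2$, and Balogh, Bollob\'as, Duminil-Copin and Morris \cite{BBDM12} for all $d$, proved that
\begin{equation}\label{eq:sharp}
p_c(n)=\Big(\frac{\lambda+o(1)}{\ln n}\Big)^{d-1},\quad\text{as } n\to\infty,
\end{equation}
where $\lambda=\lambda(d,2)\in(0,\infty)$ is an explicit integral, equal to $\pi^2/18$ for $d=2$. In the plane the difference $\pi^2/(18\ln n)-p_c(n)$ is of order $(\ln n)^{-3/2}$, by results of Gravner and Holroyd \cite{GH08} and of Hartarsky and Morris \cite{HM19} (see also \cite{GHM12}). For a variant of the model, Hartarsky and Teixeira \cite{HT24} identified the constant in this second term.

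Less is known about the {\em fluctuations} of $T_n$, which are much smaller than the errors in all these expansions. They are measured by the width $p_{1-\varepsilon}(n)-p_\varepsilon(n)$ of the {\em critical window}. For $d=2$, Balogh and Bollob\'as \cite{BB03} deduced from the theorem of Friedgut and Kalai \cite{FK96} that this width is $O(\ln\ln n/(\ln n)^2)$. Gravner and Holroyd \cite{GH08} determined the order of the analogous window in the variable $n$, with $p$ fixed. Among the open problems closing their paper, they asked for the width of the window in the variable $p$, and in particular whether it is of order $(\ln n)^{-2}$.

Our main result gives the order, the constant and the limit law, in every dimension.

\begin{theo}\label{th:main}
Let $d\geq2$ and
\[
a_n:=\frac{d\,(\ln n)^d}{(d-1)\lambda^{d-1}}.
\]
Then for every $x\in\R$
\begin{equation}\label{eq:main}
P\big(a_n(T_n-p_c(n))\leq x\big)\xrightarrow[n\to\infty]{}1-2^{-e^x},
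\end{equation}
and all moments converge as well. In particular $\Var T_n\sim\pi^2/(6a_n^2)$, and for $0<\varepsilon<1/2$
\[
p_{1-\varepsilon}(n)-p_\varepsilon(n)\sim\frac1{a_n}\ln\frac{\ln\varepsilon}{\ln(1-\varepsilon)}.
\]
For $d=2$ we have $1/a_n=\pi^2/(36(\ln n)^2)$.
\end{theo}

\begin{rem}
The centring in (\ref{eq:main}) is implicit, and we do not improve the known expansions of $p_c(n)$. Nor do we treat the models in which three or more infected neighbours are required.
\end{rem}

\subsection{A phantom distribution function for the threshold}

A phantom distribution function, in the sense of O'Brien \cite{OBr87}, is the marginal law of an i.i.d.\ sequence whose extremes imitate those of a given dependent sequence (see also \cite{DJL15}). Jakubowski, Rodionov and Soja-Kukie\l a \cite{JRS21} developed this notion for stationary random fields. They build the phantom from one sequence of quantiles taken along a curve in $\N^d$, and they verify it by factorizing probabilities over blocks. No formula for any tail is needed. They also show that a phantom may be valid along some curves and not along others.

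We apply this scheme to $T_\bn$. Define the {\em critical length}
\[
L(p):=\min\{n\in\N:\ P(T_n>p)\leq e^{-1}\},\qquad 0<p<1,
\]
which is a non-increasing function of $p$. Let $G$ be the distribution function on $[0,1]$ given by
\begin{equation}\label{eq:G}
1-G(p):=\exp\big(-L(p)^{-d}\big),\qquad 0<p<1.
\end{equation}
This is the construction of \cite{JRS21} along the diagonal, written for minima.

\begin{defin}
We call $G$ a {\em phantom distribution function for the thresholds along a sequence of indices} $\bn$ if, along this sequence,
\[
\sup_{0<p<1}\big|P(T_\bn>p)-(1-G(p))^{\bn^*}\big|\to0.
\]
\end{defin}

The threshold is not literally an extreme of a stationary field, so the theorems of \cite{JRS21} cannot be quoted. In fact the approximation contains a second factor, which matters only for very elongated boxes.

\begin{theo}\label{th:phantom}
Let $n_1\leq\cdots\leq n_d$ and $n_1\to\infty$. If $d\geq3$, assume also that $n_1\geq(\ln\bn^*)^{1+\varepsilon}$ for a fixed $\varepsilon>0$. Then
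\begin{equation}\label{eq:phantom}
\sup_{0<p<1}\Big|P(T_\bn\leq p)-\Big(1-(1-G(p))^{\bn^*}\Big)\exp\Big(-n_d(1-p)^{2\bn^*/n_d}\Big)\Big|\to0.
\end{equation}
\end{theo}

Theorem \ref{th:phantom} describes the dependence on the volume. It says nothing yet about the window, because (\ref{eq:sharp}) determines $L$ only through the relation $\ln L(p)\sim\lambda p^{-1/(d-1)}$, and this is compatible with jumps and flat pieces on the relevant scale. The next theorem says that the relation may be differentiated.

\begin{theo}\label{th:regular}
As $p\to0$, uniformly for $s$ in bounded sets,
\[
\frac{L\big(p\,(1+s\,p^{1/(d-1)})\big)}{L(p)}\longrightarrow\exp\Big(-\frac{\lambda s}{d-1}\Big).
\]
\end{theo}

\begin{rem}
Comparing a large box with independent smaller ones is a classical tool in this subject \cite{AL88}, and it underlies the result of \cite{GH08} on the window in $n$. The main new step is Theorem \ref{th:regular}. We derive it from a law of large numbers for the surplus of occupied sites in a small cube conditioned to be spanned (Proposition \ref{prop:count}). In the core of the cube this law comes from exponential tilting, as in the G\"artner--Ellis theorem \cite[Section 2.3]{DZ98}. The rest of the cube is treated shell by shell, with an inequality that does not involve the error term of (\ref{eq:sharp}). For this reason no rate of convergence in (\ref{eq:sharp}) is needed.
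\end{rem}

\subsection{Example: rectangles in the plane}

For $d=2$ Theorem \ref{th:phantom} covers all shapes. It shows that $G$ is a sectorial but not a global phantom distribution function, in the terminology of \cite{JRS21}, and it tells us where the change occurs.

\begin{corol}\label{cor:rect}
Let $d=2$, $m\leq n$, $m\to\infty$ and $m/(\ln n)^2\to\gamma\in[0,\infty]$. Put $\gamma_c:=9/(2\pi^2)$.
\begin{description}
\item{\rm (i)} If $\gamma>\gamma_c$, then $G$ is a phantom distribution function along $(m,n)$. Moreover $T_{(m,n)}$, centred at its median and multiplied by $9(\ln(mn))^2/\pi^2$, converges in law to the limit in (\ref{eq:main}).
\item{\rm (ii)} If $\gamma<\gamma_c$, then $G$ is not a phantom distribution function along $(m,n)$, and
\[
P\big(-2m\ln(1-T_{(m,n)})-\ln n\leq x\big)\to\exp(-e^{-x}),\qquad x\in\R.
\]
\end{description}
\end{corol}

In case (i) the threshold behaves as a minimum: it is the first level at which a large spanned box appears somewhere. In case (ii) it behaves as a maximum: it is the level at which the last pair of adjacent empty columns disappears.

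\section{Proofs}

We write $P_p$ and $E_p$ for probabilities and expectations concerning the sites occupied at level $p$, and $I(R)$ for the event that the box $R$ is spanned. The number of sites on a longest side of $R$ is denoted by $\diam R$. Throughout,
\[
\ell=\ell(p):=p^{-1/(d-1)},\qquad \kappa:=\frac{d\lambda}{d-1},
\]
so that $p\ell^{d-1}=1$. Positive constants $c$ and $C$ depend only on $d$ and may change from line to line. Limits are taken along arbitrary sequences of parameters, and we pass to subsequences when convenient.

\subsection{Growth of spanned boxes}

A {\em slab} of a box is the set of its sites with one coordinate fixed. A slab is {\em empty} if it contains no occupied site. We use three standard deterministic facts.
\begin{description}
\item{(P1)} If $R$ is spanned and $1\leq k\leq\diam R$, then $R$ contains a spanned box $R'$ with $k\leq\diam R'\leq 3k$.
\item{(P2)} In a spanned box no two adjacent parallel slabs are both empty, and no outermost slab is empty.
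\item{(P3)} If a fully infected box is enlarged by one slab containing an infected site, then the enlarged box becomes fully infected.
\end{description}
Property (P3) is immediate. In (P2), a site of the empty set in question has at most one neighbour in the rest of the box, so the infection never enters this set. Property (P1) is the lemma of Aizenman and Lebowitz \cite{AL88}. To obtain it, start from the occupied sites and repeatedly replace two boxes at graph distance at most $2$ by the smallest box containing both. All boxes so obtained are spanned, the procedure ends with $R$, and merging boxes of diameters $a$ and $b$ gives diameter at most $a+b+1$.

From now on $\Lambda$ is a cube of side $M$, and
\[
q=q_M(p):=P_p(I(\Lambda)).
\]

\begin{lem}\label{lem:growth}
There are constants $C_0,C_1,x_0\geq1$ with the following properties. For all $M$ and $p$,
\begin{equation}\label{eq:crude}
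q\geq e^{-C_0\ell}.
\end{equation}
If $p$ is small enough, $x\geq x_0$ and $R\subset\Lambda$ is a box with $\diam R\geq x\ell$, then
\begin{equation}\label{eq:stuck}
P_p\big(I(R)\setminus I(\Lambda)\big)\leq q\,\big(\exp(C_1\ell e^{-x/2})-1\big),
\end{equation}
and consequently
\begin{equation}\label{eq:compare}
P_p(I(R))\leq q\,\exp(C_1\ell e^{-x/2}).
\end{equation}
\end{lem}

\begin{proof}
Let $R\subset\Lambda$ be any box, and let $\varphi/p$ be the number of sites in its largest slab. Enlarge $R$ to $\Lambda$ one slab at a time, by a fixed rule that always increases a shortest side. When a side grows from $k$ to $k+1$, the added slab has the size of a largest slab of the current box. It therefore has at least $\max\{\varphi/p,k^{d-1}\}$ sites. Each value of $k$ occurs at most $d$ times.

Let $\cE$ be the event that none of the added slabs is empty, and put $h(z):=-\ln(1-e^{-z})$. These slabs are disjoint and $h$ is decreasing, so
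\begin{align*}
-\ln P_p(\cE)&\leq d\sum_{k\geq1}h\big(\max\{\varphi,(k/\ell)^{d-1}\}\big)\\
&\leq d\ell\int_0^\infty h\big(\max\{\varphi,y^{d-1}\}\big)\,dy\leq C_1\ell e^{-\varphi/2}.
\end{align*}
In the last step we used that the integral is finite for $\varphi=0$ and that $h(z)\leq2e^{-z}$ for $z\geq1$. The events $\cE$ and $I(R)$ are independent, and by (P3) together they imply $I(\Lambda)$. Hence $P_p(I(R))P_p(\cE)\leq q$. Taking for $R$ a single site gives (\ref{eq:crude}). For general $R$ we get
\begin{equation}\label{eq:phi}
P_p\big(I(R)\setminus I(\Lambda)\big)\leq P_p(I(R))\big(1-P_p(\cE)\big)\leq q\,\big(\exp(C_1\ell e^{-\varphi/2})-1\big).
\end{equation}

Now let $R$ have sides $r_1\leq\cdots\leq r_d$ with $r_d\geq x\ell$. If $r_1\cdots r_{d-1}\geq\ell^{d-1}$, then $r_2\cdots r_{d-1}\geq\ell^{d-2}$ (for $d=2$ both sides equal $1$). Thus $\varphi=p\,r_2\cdots r_d\geq x$, and (\ref{eq:stuck}) follows from (\ref{eq:phi}).

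Otherwise the $r_d$ slabs perpendicular to the longest side have fewer than $1/p$ sites each. For $p\leq1/2$, property (P2) gives
\[
P_p(I(R))\leq\big(1-(1-p)^{2/p}\big)^{\lfloor r_d/2\rfloor}\leq e^{-cx\ell}.
\]
If $x\geq2C_0/c$ and $\ell\geq1/c$, then by (\ref{eq:crude}) this is at most $qe^{-x/2}$. So (\ref{eq:stuck}) holds in this case too.
\end{proof}

\subsection{Factorization over blocks}

Let $B=\prod_{i=1}^d\{1,\ldots,n_i\}$, where $n_1\leq\cdots\leq n_d$. A slab of $B$ with fixed $d$-th coordinate will be called a {\em section}. Put
\[
y:=(1-p)^{\bn^*/n_d},\qquad \mu:=n_dy^2,
\]
so that $y$ is the probability that a given section is empty. Let $\cF$ be the event that the infection in $B$ eventually fills some section. Let $\cH$ be the event that no two adjacent sections are both empty and neither outermost section is empty. Then
\begin{equation}\label{eq:FH}
I(B)=\cF\cap\cH.
\end{equation}
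One inclusion follows from (P2). For the other, note that a full section and an occupied site at distance $2$ from it infect the site between them. So on $\cH$, by (P3), a full section spreads to both ends of $B$.

Cut $B$ across the $d$-th direction, starting from one end, into $k:=\lfloor n_d/M\rfloor$ {\em layers} of $M$ sections each and a remainder. Let $b$ be the probability that a given layer contains two adjacent empty sections, and let $\cH'\supset\cH$ be the event that no layer does.

\begin{lem}\label{lem:gaps}
Let $M\to\infty$ and $n_d/M\to\infty$, and let $p\in(0,1)$ vary arbitrarily. Then
\[
P_p(\cH)=e^{-\mu}+o(1).
\]
If $\mu$ stays bounded, then also $b\to0$ and $P_p(\cH'\setminus\cH)\to0$.
\end{lem}

\begin{proof}
If $\mu\to\infty$, then $P_p(\cH)\leq(1-y^2)^{\lfloor n_d/2\rfloor}\to0$. If $\mu$ is bounded, then $y\to0$ and $My^2\to0$. The Bonferroni inequalities give
\[
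(M-1)y^2-My^3-M^2y^4\leq b\leq My^2.
\]
Hence $b\to0$ and $P_p(\cH')=(1-b)^k=e^{-\mu}+o(1)$. Finally, $P_p(\cH'\setminus\cH)\leq(k+M)y^2+2y\to0$.
\end{proof}

We say that $M$ is {\em admissible} for $p$ if
\[
\ell(\ln\ell)^3\leq M\leq\ell(\ln\ell)^5.
\]

\begin{prop}\label{prop:blocks}
Let $p\to0$, let $M$ be admissible and let $n_1/M\to\infty$. Then
\begin{equation}\label{eq:blocks}
P_p(I(B))=\big(1-(1-q)^{\bn^*/M^d}\big)e^{-\mu}+o(1)
\end{equation}
and
\begin{equation}\label{eq:F}
P_p(\cF)\geq1-(1-q)^{\bn^*/M^d}-o(1).
\end{equation}
\end{prop}

\begin{proof}
Tile $\Z^d$ by translates of $\{1,\ldots,M\}^d$, starting from this cube, and call the tiles contained in $B$ {\em cells}. Let $\cS$ be the event that some cell is spanned. There are $(1+o(1))\bn^*/M^d$ cells, and $z^{1+o(1)}-z\to0$ uniformly in $z\in[0,1]$. Therefore
\begin{equation}\label{eq:S}
P_p(\cS)=1-(1-q)^{\bn^*/M^d}+o(1).
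\end{equation}

{\em Step 1: a spanned cell is necessary.} Put $D:=\ell(\ln\ell)^2$, and call a spanned box with diameter in $[D,3D]$ a {\em nucleus}. Let $\hat q$ be the probability that $\Lambda$ contains a nucleus. There are at most $M^{2d}$ boxes in $\Lambda$, so (P1) and (\ref{eq:stuck}) give
\[
q\leq\hat q\leq q+qM^{2d}\big(\exp(C_1\ell e^{-(\ln\ell)^2/2})-1\big)=q(1+o(1)).
\]
Let $\cN$ be the event that $B$ contains a nucleus. By (P1), both $I(B)$ and $\cS$ imply $\cN$. Shift the tiling by an independent vector, uniform on $\{1,\ldots,M\}^d$. A given nucleus then lies inside a single tile with probability at least $1-3dD/M$. At most $j:=\prod_i\lfloor n_i/M+2\rfloor$ shifted tiles meet $B$, and so
\begin{equation}\label{eq:N}
(1-3dD/M)\,P_p(\cN)\leq1-(1-\hat q)^{j}.
\end{equation}
Since $jq(1-q)^{j-1}\leq1$, we have
\[
0\leq(1-q)^j-(1-\hat q)^j\leq j(\hat q-q)(1-q)^{j-1}=o(1).
\]
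Moreover $j\sim\bn^*/M^d$ and $D/M\to0$. Comparing (\ref{eq:N}) with (\ref{eq:S}) we obtain $P_p(\cN\setminus\cS)\to0$, and hence $P_p(I(B)\setminus\cS)\to0$.

{\em Step 2: a spanned cell fills a section.} Enlarge a given cell inside $B$ one slab at a time. Always increase a shortest side among those that have not reached their full length $n_i$, and stop when the first $d-1$ sides have full length. Whenever a side grows from $r$ to $r+1$, some other side has length at least $r$. Indeed, if the growing side is not the $d$-th, then the $d$-th side is such a side. If it is the $d$-th, then so is any other side that has not reached full length. The added slab thus has at least $rM^{d-2}\geq r/(p\ell)$ sites. The probability that some added slab is empty is at most
\[
\eta:=d\sum_{r\geq M}e^{-r/\ell}\leq C\ell e^{-(\ln\ell)^3},
\]
and this event is independent of the sites of the cell. If the cell is spanned and no added slab is empty, then $\cF$ occurs.

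Apply this to the first $\lceil1/(q\sqrt\eta)\rceil$ cells in some fixed order, or to all cells if there are fewer. The probability that $\cS$ occurs while none of these cells is spanned is at most $e^{-1/\sqrt\eta}$. Hence
\begin{equation}\label{eq:SF}
P_p(\cS\setminus\cF)\leq2\sqrt\eta+e^{-1/\sqrt\eta}\to0.
\end{equation}
This proves (\ref{eq:F}). Together with Step 1 and (\ref{eq:FH}) it also gives
\[
P_p(I(B))=P_p(\cS\cap\cH)+o(1).
\]

{\em Step 3: independence.} If $\mu\to\infty$, then (\ref{eq:blocks}) follows from Lemma \ref{lem:gaps}. So let $\mu$ be bounded. By the same lemma we may replace $\cH$ by $\cH'$. Let $a$ be the probability that a given layer contains a spanned cell, and let $w$ be the probability that it contains both a spanned cell and two adjacent empty sections. The first of these events is increasing and the second is decreasing, so $0\leq w\leq ab$ by Harris' inequality \cite{Har60}. The layers are independent, and therefore
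\begin{align*}
\big|P_p(\cS^c\cap\cH')-P_p(\cS^c)P_p(\cH')\big|&=(1-a-b+ab)^k-(1-a-b+w)^k\\
&\leq kab(1-a)^{k-1}\leq b\to0.
\end{align*}
Now (\ref{eq:blocks}) follows from (\ref{eq:S}) and Lemma \ref{lem:gaps}.
\end{proof}

The next lemma identifies the phantom distribution function in terms of one block.

\begin{lem}\label{lem:L}
If $p\to0$ and $M$ is admissible, then
\begin{equation}\label{eq:q}
\ln q=-(d\lambda+o(1))\ell\qquad\text{and}\qquad L(p)^d\sim M^d/q.
\end{equation}
In particular $\ln L(p)\sim\lambda\ell$.
\end{lem}

\begin{proof}
For a cube of side $n\geq\ell^2$ we have
\begin{equation}\label{eq:y}
y\leq\exp\big(-(n/\ell)^{d-1}\big)\leq e^{-\sqrt n},
\end{equation}
so that $\mu\to0$. By Proposition \ref{prop:blocks}, uniformly in $n\geq\ell^2$,
\begin{equation}\label{eq:cube}
P(T_n\leq p)=1-(1-q)^{(n/M)^d}+o(1).
\end{equation}
Fix $\varepsilon\in(0,\lambda)$ and put $n_\pm:=\lfloor e^{(\lambda\pm\varepsilon)\ell}\rfloor$. By (\ref{eq:sharp}), $p_c(n_+)<p<p_c(n_-)$ for small $p$. So (\ref{eq:cube}) gives $c(M/n_+)^d\leq q\leq C(M/n_-)^d$, and the first relation follows.

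The second relation follows from (\ref{eq:cube}) once we know that $P(T_n\leq p)\to0$ uniformly in $n<\ell^2$. Fix $x\geq x_0$ with $C_1e^{-x/2}<d\lambda/2$. If $x\ell\leq n<\ell^2$, a spanned cube of side $n$ contains a spanned box with diameter in $[x\ell,3x\ell]$. Such a box fits into a translate of $\Lambda$, so by (\ref{eq:compare})
\[
P(T_n\leq p)\leq n^{2d}q\,e^{d\lambda\ell/2}\to0.
\]
If $n<x\ell$, then two given sections are both empty with probability at least $c$. Since a spanned cube contains an occupied site and satisfies (P2),
\[
P(T_n\leq p)\leq\min\big\{pn^d,(1-c)^{\lfloor n/2\rfloor}\big\},
\]
which tends to $0$ uniformly in $n$.
\end{proof}

\subsection{The number of occupied sites in a spanned cube}

For a finite set $A\subset\Z^d$, let $Z(A)$ be the number of occupied sites in $A$ minus its mean $p|A|$.

\begin{prop}\label{prop:count}
Let $p\to0$ and let $M$ be admissible. Then for every $\varepsilon\in(0,1)$
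\[
P_p\big(|Z(\Lambda)-\kappa\ell|>2\varepsilon\ell\ \big|\ I(\Lambda)\big)\to0.
\]
\end{prop}

\begin{proof}
Fix a large number $x\geq\max\{2x_0,2/\varepsilon\}$, depending only on $d$ and $\varepsilon$. Put $u_j:=3^jx$, and let $J$ be the largest integer with $u_J\ell\leq M$. Then $u_J\leq(\ln\ell)^5$ and $J=O(\ln\ln\ell)$. If $\Lambda$ is spanned, repeated use of (P1) gives spanned boxes
\[
R_0\subset R_1\subset\cdots\subset R_J=\Lambda,\qquad u_j\ell\leq\diam R_j\leq3u_j\ell,
\]
and we can write
\begin{equation}\label{eq:split}
Z(\Lambda)=Z(R_0)+\sum_{j=0}^{J-1}Z(R_{j+1}\setminus R_j).
\end{equation}
We estimate each term for deterministic boxes and then sum over all choices of the boxes.

{\em The shells.} Let $0\leq j<J$, and let $R\subset R'\subset\Lambda$ be boxes with $\diam R\geq u_j\ell$ and $\diam R'\leq9u_j\ell$. The number of occupied sites in $R'\setminus R$ is binomial, with mean at most $(9u_j)^d\ell$, and it is independent of $I(R)$. By (\ref{eq:compare}) and Bernstein's inequality,
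\[
P_p\big(I(R),\ |Z(R'\setminus R)|>\ell/u_j\big)\leq2q\exp\big(C_1\ell e^{-u_j/2}-c\,\ell u_j^{-d-2}\big).
\]
Take $x$ so large that $C_1e^{-u/2}\leq(c/2)u^{-d-2}$ for all $u\geq x$. Then the sum of these probabilities over $j$, $R$ and $R'$ is at most
\begin{equation}\label{eq:shells}
2qJM^{4d}\exp\big(-(c/2)\,\ell(\ln\ell)^{-5(d+2)}\big)=o(q).
\end{equation}

{\em The core.} Let $R\subset\Lambda$ be a box with $x\ell\leq\diam R\leq3x\ell$, so that $p|R|\leq(3x)^d\ell$. Fix $\theta\in[-1/2,1/2]$ and put $p_\theta:=pe^\theta/(1-p+pe^\theta)$. Then
\begin{equation}\label{eq:tilt}
E_p\big(e^{\theta Z(R)};I(R)\big)=E_p\big(e^{\theta Z(R)}\big)\,P_{p_\theta}(I(R)).
\end{equation}
The first factor on the right is at most
\[
\exp\big(p|R|(e^\theta-1-\theta)\big)\leq\exp\big(\theta^2(3x)^d\ell\big).
\]
For the second factor, note that $\ell(p_\theta)=(1+o(1))e^{-\theta/(d-1)}\ell\leq2\ell$. Hence $\diam R\geq(x/2)\ell(p_\theta)$. Also, $R$ fits into a cube whose side is admissible for $p_\theta$. Applying (\ref{eq:compare}) and (\ref{eq:q}) at level $p_\theta$ we obtain, uniformly in $R$,
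\begin{align*}
P_{p_\theta}(I(R))&\leq\exp\Big(\ell\big(-d\lambda e^{-\theta/(d-1)}+2C_1e^{-x/4}+o(1)\big)\Big)\\
&\leq q\exp\Big(\ell\big(\kappa\theta+2C_1e^{-x/4}+o(1)\big)\Big).
\end{align*}
The second line uses $e^{-z}\geq1-z$ and (\ref{eq:q}) at level $p$. Thus (\ref{eq:tilt}) gives
\[
E_p\big(e^{\theta(Z(R)-\kappa\ell)};I(R)\big)\leq q\exp\Big(\ell\big(\theta^2(3x)^d+2C_1e^{-x/4}+o(1)\big)\Big).
\]
By Markov's inequality with $\theta=\pm\varepsilon/(2(3x)^d)$,
\begin{equation}\label{eq:core}
P_p\big(I(R),\ |Z(R)-\kappa\ell|>\varepsilon\ell\big)\leq2q\exp\Big(\ell\Big(-\frac{\varepsilon^2}{4(3x)^d}+2C_1e^{-x/4}+o(1)\Big)\Big).
\end{equation}
Take $x$ so large that also $2C_1e^{-x/4}\leq\varepsilon^2/(8(3x)^d)$. Then the sum of (\ref{eq:core}) over the at most $M^{2d}$ choices of $R$ is $o(q)$.

Combining this with (\ref{eq:split}) and (\ref{eq:shells}), we see that on $I(\Lambda)$, outside an event of probability $o(q)$,
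\[
|Z(\Lambda)-\kappa\ell|\leq\varepsilon\ell+\sum_{j\geq0}\frac{\ell}{3^jx}\leq2\varepsilon\ell.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{th:regular}}

Let $s$ stay bounded, and put $\delta:=s/\ell$ and $p':=p(1+\delta)$. The side $M:=\lceil\ell(\ln\ell)^4\rceil$ is admissible for both $p$ and $p'$. Since $\kappa/d=\lambda/(d-1)$, by Lemma \ref{lem:L} it is enough to prove that
\begin{equation}\label{eq:ratio}
\ln\frac{q_M(p')}{q_M(p)}-\kappa s\to0.
\end{equation}

Let $K$ be the number of occupied sites in $\Lambda$. Fix $\varepsilon\in(0,1)$ and consider the set of configurations
\[
\cA:=I(\Lambda)\cap\big\{|K-pM^d-\kappa\ell|\leq3\varepsilon\ell\big\}.
\]
We have $pM^d=O(\ell(\ln\ell)^{4d})$. Hence $(p'-p)M^d=o(\ell)$, and clearly $\ell(p')\sim\ell$. Proposition \ref{prop:count}, applied at both levels, gives
\begin{equation}\label{eq:A}
P_p(\cA)\sim q_M(p),\qquad P_{p'}(\cA)\sim q_M(p').
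\end{equation}
For a configuration in $\cA$, the logarithm of the ratio of its probabilities under $P_{p'}$ and $P_p$ equals
\[
K\ln(1+\delta)+(M^d-K)\ln\Big(1-\frac{p\delta}{1-p}\Big)=\frac{\delta\,(K-pM^d)}{1-p}+O\big(\delta^2(K+pM^d)\big).
\]
The error term is $O((\ln\ell)^{4d}/\ell)$. The main term differs from $\kappa s$ by at most $3\varepsilon|s|+o(1)$. Summing over $\cA$ and using (\ref{eq:A}), we find that the left-hand side of (\ref{eq:ratio}) is at most $3\varepsilon|s|+o(1)$ in absolute value. As $\varepsilon$ is arbitrary, (\ref{eq:ratio}) follows. \qed

\subsection{Proof of Theorem \ref{th:phantom}}

Put $W(p):=1-\exp(-\bn^*/L(p)^d)$. In view of (\ref{eq:G}), we have to show that for every sequence of levels $p$
\begin{equation}\label{eq:goal}
P_p(I(B))=W(p)e^{-\mu}+o(1).
\end{equation}

Assume first that $n_1\geq(\ln\bn^*)^{1+\varepsilon}$. Define $p^-<p^+$ by
\[
\ell(p^-)=\frac{2\ln\bn^*}{d\lambda},\qquad\ell(p^+)=\frac{\ln\bn^*}{2d\lambda}.
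\]
By Lemma \ref{lem:L}, $W(p^-)\to0$ and $W(p^+)\to1$. For $p\in[p^-,p^+]$ and admissible $M$ we have $n_1/M\to\infty$, so (\ref{eq:goal}) follows from (\ref{eq:blocks}) and (\ref{eq:q}). For $p<p^-$ both $P_p(I(B))$ and $W(p)$ tend to $0$, by monotonicity. For $p>p^+$, monotonicity and (\ref{eq:F}) at level $p^+$ give
\begin{equation}\label{eq:large}
W(p)\to1\qquad\text{and}\qquad P_p(\cF)\to1.
\end{equation}
Then (\ref{eq:goal}) follows from (\ref{eq:FH}) and Lemma \ref{lem:gaps}, used with $M=\lfloor\sqrt{n_d}\rfloor$.

It remains to consider $d=2$ and $n_1<(\ln\bn^*)^{3/2}\leq(2\ln n_2)^{3/2}$. If $\mu\to\infty$, then (\ref{eq:goal}) holds by (\ref{eq:FH}) and Lemma \ref{lem:gaps}. If $\mu=n_2(1-p)^{2n_1}$ is bounded, then $p\geq p_0:=c(\ln n_2)^{-1/2}$ for large $n_2$. Consequently $L(p)\leq L(p_0)=n_2^{o(1)}$. Furthermore $B$ contains $\lfloor n_2/n_1\rfloor$ disjoint squares of side $n_1$. By (\ref{eq:crude}) each is spanned with probability at least $e^{-C_0/p_0}=n_2^{-o(1)}$, and a spanned square contains a section. So (\ref{eq:large}) holds again, and we conclude as before. \qed

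\subsection{Proof of Theorem \ref{th:main}}

By (\ref{eq:cube}) and (\ref{eq:q}), uniformly for $p\in[p_c(n)/2,2p_c(n)]$,
\begin{equation}\label{eq:cubeL}
P(T_n>p)=\exp\big(-(n/L(p))^d\big)+o(1).
\end{equation}
In particular $(n/L(p_c(n)))^d\to\ln2$. For $p=p_c(n)$, relation (\ref{eq:sharp}) gives $\ell\sim(\ln n)/\lambda$ and $a_np\sim\kappa\ell$. Hence $p+x/a_n=p(1+s/\ell)$ with $s\to x/\kappa$. By Theorem \ref{th:regular},
\[
\Big(\frac{n}{L(p_c(n)+x/a_n)}\Big)^d\to e^x\ln2.
\]
Together with (\ref{eq:cubeL}) this proves (\ref{eq:main}). The limit is continuous and strictly increasing, so the quantiles converge, which gives the width of the window.

We turn to the moments. Let $p\in[p_c(n)/2,2p_c(n)]$. From (\ref{eq:N}) and (\ref{eq:q}),
\[
P(T_n\leq p)\leq C(n/L(p))^d.
\]
From (\ref{eq:FH}), (\ref{eq:SF}), (\ref{eq:q}) and (\ref{eq:y}),
\[
P(T_n>p)\leq P_p(\cS^c)+P_p(\cS\setminus\cF)+ny\leq\exp\big(-c(n/L(p))^d\big)+\rho_n,
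\]
where $\rho_n$ does not depend on $p$ and tends to $0$ faster than any power of $1/\ln n$. By Theorem \ref{th:regular}, for large $n$ we have $\ln L(p)-\ln L(p+1/a_n)\geq c$ for all $p$ in this interval. Since $L$ is monotone, it follows that
\[
P\big(a_n|T_n-p_c(n)|>x\big)\leq Ce^{-cx}+\rho_n,\qquad 0\leq x\leq a_np_c(n)/2.
\]
The upper end of this range is of order $\ln n$, while $a_n|T_n-p_c(n)|\leq a_n=O((\ln n)^d)$ always. So every moment of $a_n|T_n-p_c(n)|$ is bounded in $n$, and all moments in (\ref{eq:main}) converge. The limit is a reflected and shifted standard Gumbel law, whose variance is $\pi^2/6$. \qed

\subsection{Proof of Corollary \ref{cor:rect}}

Both factors in (\ref{eq:goal}) are non-decreasing in $p$. For $t>0$ put $p(t):=2\lambda t/\ln(mn)$, where $\lambda=\pi^2/18$. By Lemma \ref{lem:L}, $W(p(t))$ tends to $0$ if $t<1$ and to $1$ if $t>1$. Next,
\[
\frac{2m\,p(t)}{\ln n}\to4\lambda\gamma t=\frac{\gamma t}{\gamma_c}.
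\]
So at level $p(t)$ the factor $e^{-\mu}$ tends to $0$ if $\gamma t<\gamma_c$ and to $1$ if $\gamma t>\gamma_c$.

If $\gamma>\gamma_c$, choose $t<1$ with $\gamma t>\gamma_c$. Then $W\to0$ below $p(t)$ and $e^{-\mu}\to1$ above $p(t)$. Hence $P(T_{(m,n)}\leq p)=W(p)+o(1)$ uniformly in $p$, which is the phantom property. The median $p$ therefore satisfies $mn/L(p)^2\to\ln2$, and so $\ell=1/p\sim\ln(mn)/(2\lambda)$. Thus $\kappa\ell/p\sim9(\ln(mn))^2/\pi^2$, and the limit law follows from Theorem \ref{th:regular} exactly as (\ref{eq:main}) did.

If $\gamma<\gamma_c$, choose $t>1$ with $\gamma t<\gamma_c$. Then $e^{-\mu}\to0$ below $p(t)$ and $W\to1$ above $p(t)$. Hence, uniformly in $p$,
\[
P(T_{(m,n)}\leq p)=\exp\big(-n(1-p)^{2m}\big)+o(1),
\]
which gives the limit law in (ii). Finally $P(T_{(m,n)}\leq p(t))\to0$ while $W(p(t))\to1$, so $G$ is not a phantom distribution function along $(m,n)$. \qed

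\end{document}
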